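\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\arcs}{arcs}
\DeclareMathOperator{\sph}{s}
\DeclareMathOperator{\sn}{sn}

\title[Mutation and neighbourly spheres]{Mutation of higher-dimensional triangulations and the number of neighbourly spheres}
\author{Claude}
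\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use mutation of triangulations of even-dimensional cyclic polytopes to construct neighbourly spheres. Our first result is that, for each $d \geqslant 1$, there are $2^{\Omega(N^{d+1})}$ neighbourly simplicial $(2d+1)$-spheres with $N$ vertices. The previous lower bounds were $2^{\Omega(N \log N)}$ for $d = 1$ and $2^{\Omega(N^{d})}$ for $d \geqslant 2$. The new exponent has the same order as that of the best known lower bound for all spheres, and is optimal up to a factor of $\log N$. Our spheres are shellable, and among shellable spheres the order of the exponent is optimal. Our second result is that a closed connected $3$-manifold which has a triangulation with $n$ vertices has a neighbourly triangulation with $36n$ vertices. The construction loses so little information that the number of $3$-spheres with $n$ vertices is at most $2^{O(n \log n)}$ times the number of neighbourly $3$-spheres with $36n$ vertices. Both results are coarse forms of Kalai's conjecture that neighbourly spheres are, on a logarithmic scale, as numerous as all spheres.
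\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this paper is long sequences of bistellar flips between triangulations of an even-dimensional cyclic polytope. We show that such sequences give far more neighbourly spheres than were known to exist.

By work of Oppermann and Thomas \cite{ot}, triangulations of a $2d$-dimensional cyclic polytope model the cluster-tilting objects of a higher cluster category of type $A$. The internal $d$-simplices, or \emph{arcs}, are the indecomposable objects, and flips are mutations; see \cite{gw} for a comparison of the categorical models. The most tractable triangulations come from the slices of Iyama and Oppermann \cite{io}. Williams \cite{wil} proved that these are exactly the triangulations with acyclic quiver, and also exactly those without interior $(d+1)$-simplices. Repeatedly mutating a slice at its sources carries it through all of the arcs, and no arc has to be used twice.

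Every mutation sequence with this last property defines a $(2d+1)$-sphere in which any $d+1$ vertices span a face. In general, a simplicial $\delta$-sphere is called \emph{neighbourly} if any $\lceil \delta/2 \rceil$ of its vertices span a face. These are the spheres with the most faces for their number of vertices \cite{sta}. Write $\sph_{\delta}(N)$ for the number of combinatorial types of simplicial $\delta$-spheres with $N$ vertices, and $\sn_{\delta}(N)$ for the number of neighbourly ones, where $\delta \geqslant 3$ is fixed. Only $2^{O(N \log N)}$ spheres are boundaries of polytopes \cite{gp}. On the other hand, constructions of Kalai \cite{kal}, of Pfeifle and Ziegler \cite{pz}, and of Nevo, Santos, and Wilson \cite{nsw} have led to the bounds
\[
2^{\Omega(N^{\lceil \delta/2 \rceil})} \leqslant \sph_{\delta}(N) \leqslant 2^{O(N^{\lceil \delta/2 \rceil} \log N)}.
\]
Kalai conjectured in \cite{kal} that
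\[
\lim_{N \to \infty} \frac{\log \sn_{\delta}(N)}{\log \sph_{\delta}(N)} = 1.
\]

The evidence for this conjecture has been weakest in odd dimensions. Shemer \cite{she} and Padrol \cite{pad} constructed $2^{\Omega(N \log N)}$ neighbourly polytopes, and Novik and Zheng \cite{nz} constructed $2^{\Omega(N^{\lfloor \delta/2 \rfloor})}$ neighbourly spheres for $\delta \geqslant 4$. These are the best lower bounds of which we are aware. For odd $\delta \geqslant 5$ the exponent falls short of the prediction by a factor of at least $N$, while for $\delta = 3$ it is no larger than the exponent for polytopes. Our first result supplies the missing power of $N$.

\begin{mainthm}[Theorem~\ref{thm:count}]\label{thm:A}
For each $d \geqslant 1$, there are $2^{\Omega(N^{d+1})}$ combinatorial types of shellable neighbourly $(2d+1)$-spheres with $N$ vertices.
\end{mainthm}

Thus $\log \sn_{\delta}(N)$ is now known up to a factor of $\log N$ in every dimension, just as $\log \sph_{\delta}(N)$ is. In particular, almost all neighbourly $3$-spheres are non-polytopal. For shellable spheres there is no logarithmic gap: we show that there are $2^{\Theta(N^{\lceil \delta/2 \rceil})}$ shellable neighbourly $\delta$-spheres, which agrees with the count of all shellable spheres in \cite{bz,yan}.

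It is not known whether the factor of $\log N$ in the upper bound for $\sph_{\delta}(N)$ is necessary. In dimension three we can compare $\sn_{3}$ with $\sph_{3}$ without settling this. Walkup \cite{wal} proved that every closed connected $3$-manifold has a neighbourly triangulation, meaning one in which any two vertices span an edge. Our second result produces one from any given triangulation with only a linear increase in the number of vertices.

\begin{mainthm}[Theorem~\ref{thm:complete} and Corollary~\ref{cor:kalai}]\label{thm:B}
If a closed connected $3$-manifold has a triangulation with $n$ vertices, then it has a neighbourly triangulation with $N$ vertices for every $N \geqslant 36n$. Moreover,
\[
\log \sph_{3}(n) \leqslant \log \sn_{3}(36n) + O(n \log n).
\]
\end{mainthm}

So Kalai's conjecture holds in dimension three up to a linear rescaling of the number of vertices. We do not prove that the limit in the conjecture is $1$.

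Several earlier ideas enter the proofs. Reading a flip as a simplex of one dimension higher goes back to \cite{stt} for polygons and to \cite{kv,ram} for cyclic polytopes. Closed flip sequences of a polygon which use every diagonal once are studied in \cite{fkms}. Nevo, Santos, and Wilson add linearly many vertices to a sphere, each of them coning off a band of facets, but their spheres are not neighbourly. Novik and Zheng preserve neighbourliness, using bands which are closely related to slices, but add a single vertex. The difficulty in doing both is that the new vertices must also be neighbourly among themselves. We overcome it by making them vertices of the cyclic polytope and performing the whole construction by mutation.

Section~\ref{sect:back} collects the facts that we need about spheres, triangulations, and slices. Section~\ref{sect:spheres} constructs the mutation sequences and proves Theorem~\ref{thm:A}. Section~\ref{sect:three} applies the same sequences to $3$-manifolds and proves Theorem~\ref{thm:B}.

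\section{Background}\label{sect:back}

\subsection{Conventions}

We fix $d \geqslant 1$, and implied constants may depend on the dimension. Logarithms are to base $2$, and $[m] = \{1, \dots, m\}$. A simplex is identified with its set of vertices. If the vertices are linearly ordered, we write a simplex as an increasing tuple $A = (a_{0}, a_{1}, \dots)$. For a tuple of integers we put $\|A\| = \sum_{i} a_{i}$, and $\one$ denotes $(1, \dots, 1)$. The join of simplicial complexes is denoted by $*$.

\subsection{Balls and spheres}

The balls and spheres that we construct are piecewise linear. We use three standard facts \cite[Chapter~3]{rs}. Two $\delta$-balls which meet in a $(\delta-1)$-ball lying in both boundaries form a ball. Two $\delta$-balls which meet in their common boundary form a sphere. Removing the interior of a $\delta$-ball from a $\delta$-sphere leaves a ball.

A \emph{shelling} of a pure complex is an ordering $\tau_{1}, \dots, \tau_{p}$ of its facets such that each $\tau_{i}$ has a unique minimal face $R_{i}$ lying in no earlier facet. The following is well known.

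\begin{lemma}\label{lem:shell}
If two shellable balls $K$ and $L$ meet in their common boundary, then the sphere $K \cup L$ is shellable.
\end{lemma}
\begin{proof}
Take a shelling $\tau_{1}, \dots, \tau_{p}$ of $L$, and let $L_{i}$ be the ball formed by its first $i$ facets. The faces of $\tau_{i}$ interior to $L_{i}$ are those which contain $\tau_{i} \setminus R_{i}$. These are exactly the faces of $\tau_{i}$ which lie in no facet of $K \cup L$ outside $L_{i}$. Hence a shelling of $K$ followed by $\tau_{p}, \dots, \tau_{1}$ is a shelling.
\end{proof}

\subsection{Triangulations of cyclic polytopes}

Let $V$ be a linearly ordered set with at least $2d+2$ elements. The \emph{cyclic polytope} $C(V,2d)$ is the convex hull of points on the curve $(x, x^{2}, \dots, x^{2d})$ labelled in order by $V$. If $F \subseteq V$ has $2d$ elements, then two further vertices lie on opposite sides of the hyperplane through $F$ if and only if an odd number of elements of $F$ lie between them. Triangulations of $C(V,2d)$ have vertex set $V$ and are regarded as simplicial complexes. They depend only on the cyclic order of $V$.

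An \emph{arc} is a $(d+1)$-subset of $V$ with no two cyclically consecutive elements. Arcs $A$ and $B$ \emph{intertwine} if, possibly after exchanging their names, $a_{0} < b_{0} < a_{1} < \dots < a_{d} < b_{d}$. We write $\arcs(\cT)$ for the set of arcs which are faces of a triangulation $\cT$. We need the following results of Oppermann and Thomas \cite[Theorems~2.3, 2.4, and~4.1, Proposition~2.13, Lemmas~2.14 and~2.15]{ot}, together with Gale's description of the boundary.

\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} The map $\cT \mapsto \arcs(\cT)$ is a bijection from triangulations to sets of $\binom{|V|-d-2}{d}$ pairwise non-intertwining arcs. An arc which intertwines no arc of $\cT$ belongs to $\cT$.
\item\label{T2} A subset of $V$ is a face of $\cT$ if and only if all arcs contained in it belong to $\cT$. It is a face of $\partial C(V,2d)$ if and only if it contains no arc.
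\item\label{T3} For a $2d$-simplex $\tau = (t_{0}, \dots, t_{2d})$, put $e(\tau) = (t_{0}, t_{2}, \dots, t_{2d})$. Each arc of $\cT$ is $e(\tau)$ for exactly one $2d$-simplex $\tau$ of $\cT$.
\item\label{T4} Let $A$ and $B$ be intertwining arcs and put $\sigma = A \cup B$. If $\cT$ contains the simplices $\sigma \setminus \{b\}$ for $b \in B$, then replacing them by the simplices $\sigma \setminus \{a\}$ for $a \in A$ gives a triangulation with arcs $(\arcs(\cT) \setminus \{A\}) \cup \{B\}$. Any two triangulations which differ in a single arc are related in this way.
\end{enumerate}

We call the operation in \ref{T4} a \emph{flip}, and say that it \emph{removes} $A$, \emph{inserts} $B$, and has \emph{support} $\sigma$. A \emph{mutation sequence} is a sequence of triangulations in which consecutive terms are related by a flip. The number in \ref{T1} is also the number of arcs through any given vertex. Finally, every triangulation of a cyclic polytope is shellable \cite{ram}.

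\subsection{Slices}\label{sect:slices}

Let $m \geqslant 2d+1$ and $V_{0} = \{0, 1, \dots, m\}$. The arcs of $C(V_{0},2d)$ which avoid $0$ form the set
\[
\II = \{\, A \in [m]^{d+1} \mid a_{i+1} \geqslant a_{i} + 2 \text{ for } 0 \leqslant i < d \,\},
\]
which we order componentwise. For an order ideal $D$ of $\II$, that is, a downward-closed subset, put
\[
M(D) = \{\, A \in \II \setminus D \mid a_{0} = 1 \text{ or } A - \one \in D \,\}.
\]
The next lemma describes the triangulation given by a slice \cite[Proposition~3.7]{wil} and the mutation of a slice at a source \cite{io}. We include the proof in our notation.

\begin{lemma}\label{lem:slice}
For each order ideal $D$ there is a triangulation $\cS(D)$ of $C(V_{0},2d)$ whose arcs avoiding $0$ are the elements of $M(D)$. If $A$ is minimal in $\II \setminus D$ and $A + \one \in \II$, then $\cS(D \cup \{A\})$ is obtained from $\cS(D)$ by a flip which removes $A$ and inserts $A + \one$.
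\end{lemma}
\begin{proof}
Rename the vertex $0$ as $m+1$. The arcs are then partitioned into chains $A, A + \one, A + 2 \cdot \one, \dots$, each beginning with an arc through $1$ and ending with an arc through $m+1$. From every chain, select the first member which is not in $D$. The selected arcs in $\II$ are the elements of $M(D)$, and the number of selected arcs is that required by \ref{T1}.

Suppose that selected arcs $A$ and $B$ intertwine, with $a_{0} < b_{0}$. Then $B - \one \in D$ and $A \leqslant B - \one$, so $A \in D$, which is a contradiction. Hence the selected arcs define a triangulation $\cS(D)$. Adding a minimal element $A$ of $\II \setminus D$ to $D$ changes the selection only in the chain of $A$, from $A$ to $A + \one$.
\end{proof}

\section{Neighbourly spheres from mutation sequences}\label{sect:spheres}

We begin this section by attaching a sphere to a mutation sequence. We then construct a large family of sequences whose spheres are neighbourly and pairwise distinct.

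\subsection{The sphere of a mutation sequence}

\begin{definition}
A mutation sequence $\cT_{0}, \dots, \cT_{l}$ of triangulations of $C(V,2d)$ is a \emph{sweep} if no arc is inserted after it has been removed, and $\cT_{0}$ and $\cT_{l}$ have no arc in common. The sweep \emph{misses} an arc if that arc belongs to none of the $\cT_{i}$.

Let $\infty$ be a new vertex. The \emph{complex of the sweep} is the simplicial complex on $V \cup \{\infty\}$ whose facets are the supports of the $l$ flips together with the facets of $\infty * \cT_{0}$ and of $\infty * \cT_{l}$.
\end{definition}

\begin{proposition}\label{prop:sphere}
The complex of a sweep is a shellable $(2d+1)$-sphere. The only $(d+1)$-subsets of $V \cup \{\infty\}$ which are not faces of it are the arcs missed by the sweep.
\end{proposition}
\begin{proof}
Write $\partial C$ for $\partial C(V,2d)$. Let the $i$-th flip remove $A_{i}$, insert $B_{i}$, and have support $\sigma_{i}$. Put $K_{0} = \infty * \cT_{0}$, and obtain $K_{i}$ from $K_{i-1}$ by adding $\sigma_{i}$ and its faces. We claim that $K_{i}$ is a shellable ball with boundary $\cT_{i} \cup (\infty * \partial C)$. This holds for $i = 0$, since $\cT_{0}$ is a shellable ball with boundary $\partial C$.

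Assume the claim for $i-1$. A face of $\sigma_{i}$ which does not contain $B_{i}$ lies in $\cT_{i-1}$, by \ref{T4}, and so in $\partial K_{i-1}$. On the other hand, $B_{i}$ is not a face of $K_{i-1}$. Indeed, every proper face of $\sigma_{j}$ lies in $\cT_{j-1}$ or $\cT_{j}$, so otherwise $B_{i}$ would belong to some $\cT_{j}$ with $j < i$, and would be inserted after having been removed. Thus $B_{i}$ is the unique minimal new face of $\sigma_{i}$, and $\sigma_{i}$ meets $K_{i-1}$ in the $2d$-ball $A_{i} * \partial B_{i} \subseteq \partial K_{i-1}$. It follows that $K_{i}$ is a shellable ball, whose boundary arises from $\partial K_{i-1}$ by replacing $A_{i} * \partial B_{i}$ with $\partial A_{i} * B_{i}$. This proves the claim.

The shellable balls $K_{l}$ and $\infty * \cT_{l}$ therefore have the same boundary. A common face which avoids $\infty$ lies in $\cT_{l}$. If $F \cup \{\infty\}$ is a common face, with $F \subseteq V$, then $F$ lies in both $\cT_{0}$ and $\cT_{l}$. So $F$ contains no arc, and lies in $\partial C$ by \ref{T2}. Hence the two balls meet exactly in their boundary, and their union is a shellable sphere by Lemma~\ref{lem:shell}.

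By \ref{T2}, every $(d+1)$-subset of $V \cup \{\infty\}$ other than an arc is a face of $\infty * \partial C$. An arc is a face of the sphere if and only if it lies in some $\cT_{i}$.
\end{proof}

In particular, a sweep which misses no arc gives a neighbourly sphere. In the language of \cite{ot}, this is a sequence of mutations of cluster-tilting objects in which every indecomposable object is a summand during exactly one interval of time.

\subsection{Mutating towards a vertex}

For $d > 1$, some arcs of a triangulation cannot be flipped; see \cite[Theorem~B]{wil}. The following lemma guarantees the flips that we need. The ordering of simplices in its proof is a version of one used by Rambau \cite{ram}.

\begin{lemma}\label{lem:pull}
Let $\cT$ and $\cT'$ be triangulations of $C(V,2d)$. Suppose that there is a vertex $v$ which lies in every arc of $\arcs(\cT') \setminus \arcs(\cT)$. Then there is a mutation sequence from $\cT$ to $\cT'$ which removes each arc of $\arcs(\cT) \setminus \arcs(\cT')$ once, inserts each arc of $\arcs(\cT') \setminus \arcs(\cT)$ once, and removes or inserts nothing else.
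\end{lemma}
\begin{proof}
It suffices to find a sequence in which every flip removes an arc avoiding $v$ and inserts an arc containing $v$. We use induction on the number of arcs of $\cT$ which avoid $v$. Shift the order of $V$ cyclically so that $v$ is the last vertex. Let $U$ and $U'$ be the sets of $2d$-simplices of $\cT$ and $\cT'$ which avoid $v$. By \ref{T2}, we have $U' \subseteq U$. By \ref{T3}, the arcs avoiding $v$ in $\cT$ and $\cT'$ form the sets $e(U)$ and $e(U')$. If $U = U'$, then no arc of $\cT'$ intertwines an arc of $\cT$, since two arcs through $v$ cannot intertwine. In this case $\cT = \cT'$, by \ref{T1}.

Otherwise, give each $2d$-simplex $(t_{0}, \dots, t_{2d})$ the \emph{weight}
\[
(t_{2d}, -t_{2d-1}, t_{2d-2}, \dots, -t_{1}, t_{0}),
\]
where the vertices are numbered in order. Choose $\tau = (t_{0}, \dots, t_{2d})$ in $U \setminus U'$ with lexicographically largest weight. Let $j$ be odd and put $F = \tau \setminus \{t_{j}\}$. An odd number of elements of $F$ exceed $t_{j}$, so $t_{j}$ and $v$ lie on opposite sides of $F$. Hence $F$ is not in the boundary, and lies in a second simplex $\rho = F \cup \{w\}$ of $\cT$. Here $w$ is on the same side of $F$ as $v$, and so has an even index in $\rho$.

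We claim that $w = v$. Suppose not, so that $\rho \in U$. If $w > t_{j}$, then the last index at which $\rho$ and $\tau$ differ is that of $w$, which is even, and $\rho$ has the larger entry there. If $w < t_{j}$, then this index is $j$, which is odd, and $\rho$ has the smaller entry there. In both cases $\rho$ has larger weight than $\tau$, so $\rho \in U'$. The second simplex of $\cT'$ containing $F$ lies on the side opposite to $v$. It therefore belongs to $U' \subseteq U$, and must be $\tau$. This contradicts $\tau \notin U'$, and proves the claim.

Put $A = e(\tau)$ and $B = (t_{1}, t_{3}, \dots, t_{2d-1}, v)$. We have shown that $\cT$ contains $(A \cup B) \setminus \{b\}$ for every $b \in B$, so there is a flip which removes $A$ and inserts $B$. By the uniqueness in \ref{T3}, $A \notin e(U')$. Hence the new triangulation still contains every arc of $\cT'$ which avoids $v$, and the induction hypothesis applies.
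\end{proof}

\subsection{The sweep of a height function}\label{sect:height}

Mutating slices alone gives no freedom, since the supports of the flips are always sets of the form $A \cup (A + \one)$. We gain freedom by interrupting the process. From one slice we mutate to the triangulation in which every arc contains $0$, and from there to a later slice. This would reuse the arcs through $0$, so we supply a new copy of the vertex $0$ for each interruption.

Keep the notation of Section~\ref{sect:slices}, let $r \geqslant 2$, and put
\[
V = \{\, o_{1} < \dots < o_{r} < 1 < \dots < m \,\}.
\]
An arc of $C(V,2d)$ either belongs to $\II$ or has first vertex $o_{k}$ for some $k$. For $k \in [r]$, let $\cF^{k}$ consist of
\begin{itemize}
\item all arcs with first vertex $o_{k}$, and
\item all arcs with first vertex $o_{j}$ for some $j < k$ and last vertex $m$.
\end{itemize}
Given a triangulation $\cS$ of $C(V_{0},2d)$, obtain $\cS^{k}$ from $\cF^{k}$ by deleting $\{o_{k}\} \cup G$ whenever $\{0\} \cup G$ is an arc of $C(V_{0},2d)$ not in $\cS$, and adding the arcs of $\cS$ which lie in $\II$. Note that the deleted arcs avoid $m$.

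\begin{lemma}\label{lem:lift}
Both $\cF^{k}$ and $\cS^{k}$ are the sets of arcs of triangulations of $C(V,2d)$.
\end{lemma}
\begin{proof}
We verify \ref{T1}. The set $\cF^{1}$ consists of the arcs through $o_{1}$, and so has the right size. To pass from $\cF^{k}$ to $\cF^{k+1}$, one deletes the arcs with first vertex $o_{k}$ which avoid $m$, and adds the arcs with first vertex $o_{k+1}$. Replacing each vertex by its successor is a bijection between these two sets. Hence every $\cF^{k}$ has the right size. Since $\cS$ has as many arcs as there are arcs through $0$, we also have $|\cS^{k}| = |\cF^{k}|$.

Of two intertwining arcs, the one which starts first also ends first. So an arc of $\cF^{k}$ with first vertex $o_{j}$, where $j < k$, intertwines no arc of $\cF^{k}$ or $\II$. Two arcs through $o_{k}$ do not intertwine, and neither do two arcs of $\cS$. Finally, if an arc $\{o_{k}\} \cup G$ with first vertex $o_{k}$ intertwines $A \in \II$, then $G \subseteq \{2, \dots, m-1\}$ and $\{0\} \cup G$ intertwines $A$. If $A$ belongs to $\cS$, then $\{0\} \cup G$ does not, and so $\{o_{k}\} \cup G$ has been deleted.
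\end{proof}

We use $\cF^{k}$ and $\cS^{k}$ for these triangulations too. The times of the interruptions are recorded by a function on $\II$.

\begin{definition}
A \emph{height function} is an order-preserving map $h \colon \II \to [r-1]$ such that $h(A) = 1$ if $a_{0} = 1$, and $h(A) \leqslant h(A - \one) + 1$ if $a_{0} > 1$.

A subset $X \subseteq \II$ is \emph{optional} for $h$ if every $A \in X$ satisfies the following.
\begin{enumerate}
\item We have $a_{0} > 1$ and $h(A - \one) = h(A)$.
\item If $B \in \II$, $B \geqslant A$, and $h(B) = h(A)$, then $B \in X$.
\end{enumerate}
\end{definition}

Theorem~\ref{thm:A} needs only $X = \varnothing$. Other optional sets will appear in Section~\ref{sect:three}.

\begin{proposition}\label{prop:sweep}
Let $h$ be a height function and let $X$ be optional for $h$. There is a sweep from $\cF^{1}$ to $\cF^{r}$ which misses exactly the arcs in $X$. The facets of its complex which are contained in $[m]$ are the sets $A \cup (A + \one)$ such that $A \in \II$, $A + \one \in \II \setminus X$, and $h(A) = h(A + \one)$.
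\end{proposition}
\begin{proof}
Let $D_{k}$ be the order ideal $\{\, A \in \II \mid h(A) \leqslant k \,\}$, so that $D_{0} = \varnothing$. For $k \in [r-1]$, put
\[
E_{k} = \{\, A \in \II \mid A + \one \in \II \setminus X \text{ and } h(A) = h(A + \one) = k \,\}.
\]
Then $D_{k-1} \cup E_{k}$ is an order ideal. To see this, let $B \leqslant A$ with $A \in E_{k}$ and $B \in \II \setminus D_{k-1}$. We have $B + \one \in \II$ and $h(B) = h(B + \one) = k$. Also $B + \one \notin X$, since otherwise $A + \one \in X$. Hence $B \in E_{k}$.

Write $\cS_{k} = \cS(D_{k-1})$ and $\widehat{\cS}_{k} = \cS(D_{k-1} \cup E_{k})$. The sweep consists of $r-1$ rounds. Round $k$ has four stages,
\[
\cF^{k} \overset{\text{(a)}}{\longrightarrow} (\cS_{k})^{k} \overset{\text{(b)}}{\longrightarrow} (\cS_{k})^{k+1} \overset{\text{(c)}}{\longrightarrow} (\widehat{\cS}_{k})^{k+1} \overset{\text{(d)}}{\longrightarrow} \cF^{k+1},
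\]
which are defined as follows.
\begin{enumerate}[label=(\alph*)]
\item Every arc of $\cF^{k}$ not in $(\cS_{k})^{k}$ contains $o_{k}$. We take the sequence from $(\cS_{k})^{k}$ to $\cF^{k}$ given by Lemma~\ref{lem:pull} and reverse it. This stage removes arcs with first vertex $o_{k}$ and inserts the arcs in $M(D_{k-1})$.
\item The arcs with first vertex $o_{k}$ and last vertex $m$ lie in $(\cS_{k})^{k}$. Hence every arc of $(\cS_{k})^{k+1}$ not in $(\cS_{k})^{k}$ contains $o_{k+1}$, and we apply Lemma~\ref{lem:pull}. This stage removes arcs with first vertex $o_{k}$ and inserts arcs with first vertex $o_{k+1}$.
\item We add the elements $A$ of $E_{k}$ to $D_{k-1}$ one at a time, in increasing order of $\|A\|$. By Lemma~\ref{lem:slice}, each addition replaces $A$ by $A + \one$ in the triangulation of $C(V_{0},2d)$, and leaves the arcs through $0$ unchanged. It therefore has the same effect on the triangulation of $C(V,2d)$, where it is a flip by \ref{T4}.
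\item We apply Lemma~\ref{lem:pull} with $v = o_{k+1}$. This stage removes arcs in $\II$ and inserts arcs with first vertex $o_{k+1}$.
\end{enumerate}

An arc with first vertex $o_{k}$ can only be inserted in round $k-1$ and can only be removed in round $k$. It is not missed, since it belongs to $\cF^{k}$.

No arc in $\II$ belongs to $\cF^{1}$. By the definition of a height function, $M(D_{k-1})$ consists of the arcs $A$ with $h(A) = k$ for which $a_{0} = 1$ or $h(A - \one) = k-1$. None of these lies in $X$. The remaining arcs with $h(A) = k$ have $h(A - \one) = k$, and stage (c) inserts exactly those which are not in $X$. So each arc $A \in \II \setminus X$ is inserted exactly once, in round $h(A)$, and the arcs in $X$ are never inserted.

The vertices $o_{1}$ and $m$ are cyclically consecutive, so no arc of $\cF^{r}$ contains $o_{1}$. Hence $\cF^{1}$ and $\cF^{r}$ have no common arc, and the sequence is a sweep. The supports of the flips in stages (a), (b), and (d) all contain some $o_{k}$. The facets contained in $[m]$ thus come from stage (c), and are as stated.
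\end{proof}

\begin{example}
Let $d = 1$, $m = 4$, and $r = 3$, and write $a, b, c$ for $o_{1}, o_{2}, o_{3}$. Then $\II = \{13, 14, 24\}$ and there are two height functions, distinguished by $h(24)$. Both sweeps start from the triangulation $\{ac, a1, a2, a3\}$ of the heptagon with the flips
\[
a2 \to 13, \quad a3 \to 14, \quad ac \to b1, \quad a1 \to b4.
\]
They continue as follows.
\begin{align*}
h(24) = 1\colon &\quad 13 \to 24, \quad 14 \to b2, \quad 24 \to b3, \quad b1 \to c2, \quad b2 \to c3, \quad b3 \to c4;\\
h(24) = 2\colon &\quad 14 \to b3, \quad 13 \to b2, \quad b3 \to 24, \quad b1 \to c2, \quad b2 \to c4, \quad 24 \to c3.
\end{align*}
Each sweep uses all $14$ diagonals, and gives a neighbourly $3$-sphere with $8$ vertices and $20$ facets. Only the first sphere has $1234$ as a facet.
\end{example}

\subsection{Counting}

It remains to find many height functions.

\begin{lemma}\label{lem:heights}
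Let $m$ be even and $r \geqslant m/2 + 1$. For every map $\varepsilon \colon \II \to \{0,1\}$, the formula
\[
h_{\varepsilon}(A) = \min\left( a_{0}, \left\lceil \frac{\|A\| + \varepsilon(A)}{2d+2} \right\rceil \right)
\]
defines a height function. If $a_{0} \geqslant m/2$, then the minimum is attained by the second term.
\end{lemma}
\begin{proof}
We have $1 \leqslant \|A\| + \varepsilon(A) \leqslant (d+1)m$, so the second term lies in $[m/2]$. This gives the last assertion. It also shows that $h_{\varepsilon}$ takes values in $[r-1]$, and has value $1$ when $a_{0} = 1$.

If $A \leqslant B$ and $A \neq B$, then $\|A\| + \varepsilon(A) \leqslant \|B\|$, so $h_{\varepsilon}$ is order-preserving. In passing from $A - \one$ to $A$, the numerator grows by at most $d + 2 \leqslant 2d+2$. Hence each of the two terms grows by at most $1$.
\end{proof}

We can now prove our first main result.

\begin{theorem}\label{thm:count}
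The number of combinatorial types of shellable neighbourly $(2d+1)$-spheres with $N$ vertices is at least $2^{(c_{d} - o(1))N^{d+1}}$, where
\[
c_{d} = \frac{1}{3^{d+1}(2d+2)(d+1)!}.
\]
\end{theorem}
\begin{proof}
For large $N$, put $m = 2\lfloor (N-2)/3 \rfloor$ and $r = N - m - 1$, so that $r \geqslant m/2 + 1$. By Propositions~\ref{prop:sphere} and~\ref{prop:sweep} with $X = \varnothing$, each height function $h$ gives a shellable neighbourly $(2d+1)$-sphere on the $N$ vertices $V \cup \{\infty\}$. Whenever $A$ and $A + \one$ lie in $\II$, the difference $h(A + \one) - h(A)$ is $0$ if $A \cup (A + \one)$ is a facet, and is $1$ otherwise. Since $h(A) = 1$ when $a_{0} = 1$, the labelled sphere determines $h$.

If $a_{0} \geqslant m/2$ and $2d+2$ divides $\|A\|$, then Lemma~\ref{lem:heights} gives
\[
h_{\varepsilon}(A) = \frac{\|A\|}{2d+2} + \varepsilon(A).
\]
So there are at least $2^{f}$ height functions, where $f$ is the number of such $A \in \II$. Once $a_{0}, \dots, a_{d-1}$ are fixed, the last entry ranges over an interval, in which we prescribe its residue modulo $2d+2$. Hence
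\[
f = \frac{1}{2d+2} \cdot \frac{(m/2)^{d+1}}{(d+1)!} + O(m^{d}) = (c_{d} + o(1))N^{d+1}.
\]
A combinatorial type has at most $N!$ labellings, and $\log N! = o(N^{d+1})$.
\end{proof}

In even dimensions the corresponding lower bound for neighbourly spheres is due to Novik and Zheng \cite{nz}. We recover it from slices in order to include shellability.

\begin{corollary}\label{cor:shellable}
For every $\delta \geqslant 3$, the number of combinatorial types of shellable neighbourly $\delta$-spheres with $N$ vertices is $2^{\Theta(N^{\lceil \delta/2 \rceil})}$.
\end{corollary}
\begin{proof}
A $\delta$-sphere with $N$ vertices has $O(N^{\lceil \delta/2 \rceil})$ facets \cite{sta}. Benedetti and Ziegler \cite{bz} prove that shellable spheres are locally constructible, and that there are at most $2^{\delta^{2}p}$ types of locally constructible $\delta$-spheres with $p$ facets. This gives the upper bound.

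For odd $\delta$ the lower bound is Theorem~\ref{thm:count}. For $\delta = 2d \geqslant 4$, take $m = N - 2$. Each order ideal $D$ of $\II$ gives a sphere $\cS(D) \cup (\infty * \partial C(V_{0},2d))$, which is neighbourly by \ref{T2}. It is shellable by Lemma~\ref{lem:shell}, since boundaries of polytopes are shellable. By the proof of Lemma~\ref{lem:slice}, the labelled sphere determines $D$. Some level set of $A \mapsto \|A\|$ is an antichain of size $\Omega(m^{d})$, so there are $2^{\Omega(m^{d})}$ order ideals. As $d \geqslant 2$, dividing by $N!$ does not affect this estimate.
\end{proof}

\section{Completing triangulations of 3-manifolds}\label{sect:three}

In this section $d = 1$, and triangulations of manifolds are simplicial complexes. Our strategy is to glue a given triangulation to a sphere which supplies exactly the edges that it lacks. We first create a ball along which to glue, and then obtain the sphere from an optional set.

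\subsection{A spanning edge}

We recall the operation of \emph{splitting} a vertex $v$ of a triangulated $3$-manifold along a cycle $\gamma$ in its link. The cycle divides the link into discs $R$ and $R'$, and we replace the star of $v$ by
\[
(x * R) \cup (x' * R') \cup (xx' * \gamma),
\]
where $xx'$ is an edge on two new vertices. The result triangulates the same manifold.

\begin{lemma}\label{lem:spanning}
Let $\Delta$ be a triangulation of a closed connected $3$-manifold with $n$ vertices. The manifold has a triangulation $\Delta'$ with $3n-6$ vertices containing an edge $z_{1}z_{2}$ whose link passes through all other vertices. Moreover, $\Delta$ can be recovered from $\Delta'$ by $n-2$ operations, each of which is specified by a bounded number of vertices.
\end{lemma}
\begin{proof}
Subdivide a tetrahedron with a new vertex $z$. The link of $z$ has a Hamiltonian cycle, that is, a cycle through all vertices of that link. We enlarge the link while preserving this property.

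Suppose that some vertex lies outside the star of $z$. By connectedness, there is such a vertex $w$ which is adjacent to a neighbour $v$ of $z$. Let $a$ and $b$ be the neighbours of $v$ on the Hamiltonian cycle. The link of $v$ is a triangulated $2$-sphere containing $w$ and the edges $za$ and $zb$. Its graph is $3$-connected, so by Menger's theorem it contains paths from $w$ to $a$, to $b$, and to $z$ which meet only in $w$. Extending the first two paths to $z$ gives internally disjoint paths $P_{1}, P_{2}, P_{3}$ from $w$ to $z$, where $P_{1}$ ends with $az$ and $P_{2}$ ends with $bz$. They divide the link of $v$ into discs $R_{1}, R_{2}, R_{3}$, where $R_{i}$ is bounded by the two paths other than $P_{i}$.

Split $v$ along $P_{2} \cup P_{3}$ into $v_{1}$ and $v'$, with $v_{1}$ on the side of $R_{1}$. Then split $v'$ along the cycle formed by $P_{1}$ and the path $w, v_{1}, z$ into $v_{2}$ and $v_{3}$, with $v_{2}$ on the side of $R_{2}$. The star of $v$ has now been replaced by the complexes
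\[
v_{i} * R_{i} \quad \text{and} \quad v_{i}v_{j} * P_{k} \qquad (\{i,j,k\} = \{1,2,3\})
\]
and the two tetrahedra $v_{1}v_{2}v_{3}z$ and $v_{1}v_{2}v_{3}w$. Since $zw$ is not an edge, we may replace these two tetrahedra by the three tetrahedra $v_{i}v_{j}zw$.

In the link of $z$, the vertex $v$ has been replaced by $v_{1}, v_{2}, v_{3}$, and $w$. Replacing $a, v, b$ by $a, v_{2}, w, v_{3}, v_{1}, b$ gives a Hamiltonian cycle of the new link. After $n-4$ such steps, the link of $z$ contains all other vertices, of which there are $4 + 3(n-4) = 3n-8$. Splitting $z$ along the Hamiltonian cycle into $z_{1}$ and $z_{2}$ gives $\Delta'$.

To recover $\Delta$, first contract $z_{1}z_{2}$. Then undo each step by reversing the replacement of tetrahedra and identifying $v_{1}, v_{2}, v_{3}$. Finally, undo the subdivision.
\end{proof}

\subsection{Supplying the missing edges}

\begin{theorem}\label{thm:complete}
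If a closed connected $3$-manifold has a triangulation $\Delta$ with $n$ vertices, then it has a neighbourly triangulation with $N$ vertices for every $N \geqslant 36n$.
\end{theorem}
\begin{proof}
Take $\Delta'$ as in Lemma~\ref{lem:spanning}. Put $t = 3n-8$, $m = 8t$, and $r = N - m - 1$, so that $r \geqslant m/2 + 1$, and let $V$ be as in Section~\ref{sect:height}. Label the vertices in the link of $z_{1}z_{2}$, in cyclic order, by the integers $u_{i} = 4t + 4i$ for $i \in [t]$. Label $z_{1}$ by $\infty$ and $z_{2}$ by $o_{1}$. In this way the vertices of $\Delta'$ become elements of $V \cup \{\infty\}$. The tetrahedra $\{\infty, o_{1}, u_{i}, u_{i+1}\}$ for $i \in [t-1]$ form a ball $Z \subseteq \Delta'$, all of whose vertices and edges lie in $\partial Z$.

Let $X_{1} \subseteq \II$ consist of the arcs
\[
(u_{i}, u_{i}+3), \quad (u_{i}+1, u_{i}+3), \quad (u_{i}, u_{i}+4) \qquad (i \in [t-1]),
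\]
and let $X_{2} \subseteq \II$ consist of the edges $(u_{i}, u_{j})$ of $\Delta'$ with $j \geqslant i+2$. Let $h$ be the height function of Lemma~\ref{lem:heights} with $\varepsilon = 0$, so that $h(A) = \lceil \|A\|/4 \rceil$ whenever $a_{0} \geqslant 4t$.

We claim that $X = X_{1} \cup X_{2}$ is optional for $h$. Every $A \in X$ has $a_{0} > 4t$, and $\|A\|$ is congruent to $0$ or $3$ modulo $4$. Hence $h(A - \one) = h(A)$. If $4$ divides $\|A\|$, then every arc strictly above $A$ has greater height. Otherwise $A = (u_{i}, u_{i}+3)$, and the arcs of the same height strictly above it are $(u_{i}+1, u_{i}+3)$ and $(u_{i}, u_{i}+4)$, which lie in $X$. This proves the claim. Proposition~\ref{prop:sweep} now gives a sweep from $\cF^{1}$ to $\cF^{r}$ which misses exactly $X$.

Let $\cT$ be the triangulation of the polygon $C(V,2)$ consisting of $X_{1}$ and all arcs through $o_{1}$ which cross no member of $X_{1}$. By Lemma~\ref{lem:pull}, there is a mutation sequence from $\cT$ to $\cF^{1}$ which removes the arcs in $X_{1}$ and inserts arcs through $o_{1}$. Placing it before the sweep above, we obtain a sweep from $\cT$ to $\cF^{r}$ which misses exactly $X_{2}$. By Proposition~\ref{prop:sphere}, its complex $\Sigma$ is a $3$-sphere with $N$ vertices in which the only pairs that are not edges are those in $X_{2}$. Since $\cT$ contains the triangles $\{o_{1}, u_{i}, u_{i+1}\}$, we have $Z \subseteq \Sigma$.

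A common face of $\Delta'$ and $\Sigma$ cannot contain both $u_{i}$ and $u_{j}$ with $j \geqslant i+2$, by the definition of $X_{2}$. It is therefore a face of $Z$, so $\Delta' \cap \Sigma = Z$. Remove the interior faces of $Z$ from $\Delta' \cup \Sigma$. The resulting complex is obtained from $\Delta'$ by replacing the ball $Z$ with the ball $\Sigma \setminus \operatorname{int} Z$, which has the same boundary. Hence it triangulates the same manifold. It contains all edges of $\Sigma$ and of $\Delta'$, and so is neighbourly.
\end{proof}

\begin{corollary}\label{cor:kalai}
We have $\log \sph_{3}(n) \leqslant \log \sn_{3}(36n) + O(n \log n)$. In particular,
\[
\limsup_{N \to \infty} \frac{\log \sn_{3}(N)}{\log \sph_{3}(N)} \geqslant \frac{1}{36^{2}}.
\]
\end{corollary}
\begin{proof}
For each combinatorial type of $3$-sphere $\Delta$ with $n$ vertices, carry out the construction of Theorem~\ref{thm:complete} with $N = 36n$. Suppose that we know the type of the resulting neighbourly sphere. There are at most $N!$ possibilities for its labelling. The labelling determines the $2$-sphere $\partial Z$, and $\Delta'$ is obtained by replacing one of its two sides with $Z$. By Lemma~\ref{lem:spanning}, there are then $n^{O(n)}$ possibilities for $\Delta$. So at most $2^{O(n \log n)}$ types of sphere give the same type of neighbourly sphere, which proves the inequality.

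Put $g(n) = \log \sph_{3}(n)$. Then $g(n) = \Omega(n^{2})$ by Theorem~\ref{thm:count}, so the inequality gives $\log \sn_{3}(36n) \geqslant (1 - o(1))g(n)$. Also $g(n) = O(n^{2} \log n)$, since a $3$-sphere with $n$ vertices has $O(n^{2})$ facets. Hence, for each $\eta > 0$, there are infinitely many $n$ with $g(36n) \leqslant (36^{2} + \eta)g(n)$. The bound on the upper limit follows.
\end{proof}

\begin{remark}
Theorem~\ref{thm:complete} cannot hold for all manifolds of higher odd dimension, because a complex in which any three vertices span a face is simply connected. We do not know whether the comparison between $\sph_{\delta}$ and $\sn_{\delta}$ in Corollary~\ref{cor:kalai} extends to $\delta > 3$.
\end{remark}

\begin{thebibliography}{FKMS20}

\bibitem[BZ11]{bz} B.~Benedetti and G.~M.~Ziegler. On locally constructible spheres and balls. \emph{Acta Math.} 206 (2011), 205--243.

\bibitem[FKMS20]{fkms} S.~Felsner, L.~Kleist, T.~M\"utze, and L.~Sering. Rainbow cycles in flip graphs. \emph{SIAM J. Discrete Math.} 34 (2020), 1--39.

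\bibitem[GP86]{gp} J.~E.~Goodman and R.~Pollack. Upper bounds for configurations and polytopes in $\mathbb{R}^{d}$. \emph{Discrete Comput. Geom.} 1 (1986), 219--227.

\bibitem[GW26]{gw} M.~Gorsky and N.~J.~Williams. Relations between categorifications of higher-dimensional type $A$ cluster combinatorics. arXiv:2605.27263.

\bibitem[IO11]{io} O.~Iyama and S.~Oppermann. $n$-representation-finite algebras and $n$-APR tilting. \emph{Trans. Amer. Math. Soc.} 363 (2011), 6575--6614.

\bibitem[Kal88]{kal} G.~Kalai. Many triangulated spheres. \emph{Discrete Comput. Geom.} 3 (1988), 1--14.

\bibitem[KV91]{kv} M.~M.~Kapranov and V.~A.~Voevodsky. Combinatorial-geometric aspects of polycategory theory: pasting schemes and higher Bruhat orders (list of results). \emph{Cahiers Topologie G\'eom. Diff\'erentielle Cat\'eg.} 32 (1991), 11--27.

\bibitem[NSW16]{nsw} E.~Nevo, F.~Santos, and S.~Wilson. Many triangulated odd-dimensional spheres. \emph{Math. Ann.} 364 (2016), 737--762.

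\bibitem[NZ24]{nz} I.~Novik and H.~Zheng. Many neighborly spheres. \emph{Math. Ann.} 388 (2024), 969--984.

\bibitem[OT12]{ot} S.~Oppermann and H.~Thomas. Higher-dimensional cluster combinatorics and representation theory. \emph{J. Eur. Math. Soc.} 14 (2012), 1679--1737.

\bibitem[Pad13]{pad} A.~Padrol. Many neighborly polytopes and oriented matroids. \emph{Discrete Comput. Geom.} 50 (2013), 865--902.

\bibitem[PZ04]{pz} J.~Pfeifle and G.~M.~Ziegler. Many triangulated $3$-spheres. \emph{Math. Ann.} 330 (2004), 829--837.

\bibitem[Ram97]{ram} J.~Rambau. Triangulations of cyclic polytopes and higher Bruhat orders. \emph{Mathematika} 44 (1997), 162--194.

\bibitem[RS72]{rs} C.~P.~Rourke and B.~J.~Sanderson. \emph{Introduction to piecewise-linear topology}. Springer, 1972.

\bibitem[She82]{she} I.~Shemer. Neighborly polytopes. \emph{Israel J. Math.} 43 (1982), 291--314.

\bibitem[STT88]{stt} D.~D.~Sleator, R.~E.~Tarjan, and W.~P.~Thurston. Rotation distance, triangulations, and hyperbolic geometry. \emph{J. Amer. Math. Soc.} 1 (1988), 647--681.

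\bibitem[Sta75]{sta} R.~P.~Stanley. The upper bound conjecture and Cohen--Macaulay rings. \emph{Stud. Appl. Math.} 54 (1975), 135--142.

\bibitem[Wal70]{wal} D.~W.~Walkup. The lower bound conjecture for $3$- and $4$-manifolds. \emph{Acta Math.} 125 (1970), 75--107.

\bibitem[Wil21]{wil} N.~J.~Williams. Quiver combinatorics for higher-dimensional triangulations. arXiv:2112.09189.

\bibitem[Yan24]{yan} Y.~Yang. The Nevo--Santos--Wilson spheres are shellable. \emph{Electron. J. Combin.} 31 (2024).

\end{thebibliography}

\end{document}
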